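\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ent}{\mathbf h}

\title{Aleksandrov estimates with the optimal exponent for kinetic Kolmogorov equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Aleksandrov's maximum principle, with optimal integrability of the source, for Kolmogorov operators in non-divergence form whose coefficients are merely measurable in all variables. For the kinetic operator with $d$ velocity variables, the source may belong to $L^p$ for any $p>2d+1$, as for constant coefficients, in two situations: the ellipticity ratio is below an absolute constant, or the diffusion is isotropic and the ratio is at most $(d+3)/5$. The first condition is of the right order: above a second absolute constant, the critical exponent is at least $1+7d/3$ in every dimension. The positive results hold at the Lorentz endpoint and for non-Markovian It\^o processes, and have versions for every linear drift satisfying H\"ormander's condition.
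\end{abstract}

\noindent\textbf{MSC}: 35B45, 35B50, 35K65, 35H10, 60H10

\section{Introduction}

The Schauder theory of Kolmogorov equations tolerates coefficients that are measurable in time, and in \cite{LPP} it was brought to its optimal form under H\"older continuity in space. Some spatial regularity is needed for that theory \cite{DW}. When there is none, the basic a priori bound is Aleksandrov's maximum principle, which controls a subsolution by an $L^p$ norm of the source. For kinetic equations it was obtained only recently \cite{HZ,LMMNSZ}, for large $p$, and it yields the kinetic Krylov--Safonov theorem. The best value of $p$ is the subject of a conjecture of Loher, Mooney and Mouhot \cite{LMM}. In this article we find that value in two regimes which do not shrink as the dimension grows, for coefficients depending arbitrarily on all variables.

The model case is the kinetic operator
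\begin{equation}\label{kin}
 \frac12\sum_{i,j=1}^d a_{ij}(t,v,x)\partial_{v_iv_j}+v\cdot\nabla_x+\partial_t,\qquad (t,v,x)\in\R\times\R^d\times\R^d,
\end{equation}
associated with the Langevin system $dV_t=A^{1/2}(t,V_t,X_t)dW_t$, $dX_t=V_tdt$, where $A=(a_{ij})$. More generally, let $d\le N$ and consider on $\R\times\R^N$ the operator
\begin{equation}\label{L}
 \LL=\frac12\sum_{i,j=1}^d a_{ij}(t,z)\partial_{z_iz_j}+\sum_{i=1}^da_i(t,z)\partial_{z_i}+a(t,z)+Y,\qquad Y=\partial_t+\langle Bz,\nabla\rangle,
\end{equation}
where $B$ is a constant matrix. Our standing assumptions are the following.
\begin{itemize}
\item[\textbf{(H.1)}] The coefficients are measurable, $A$ is symmetric with $\lambda I_d\le A\le\Lambda I_d$ for some $0<\lambda\le \Lambda$, $|(a_1,\dots,a_d)|\le H$ and $-H\le a\le0$.
\item[\textbf{(H.2)}] The Lie algebra generated by $\partial_{z_1},\dots,\partial_{z_d},Y$ has rank $N+1$.
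\end{itemize}
We write $K=\Lambda/\lambda$ for the ellipticity ratio.

If $A$ is constant, the Green function of \eqref{kin} is locally in $L^q$ exactly when $q<1+\frac1{2d}$. Hence no Aleksandrov estimate can hold for $p\le2d+1$. We call $p>2d+1$ the \emph{scaling range}, and we ask how rough the coefficients may be before this range is lost. Theorems \ref{main} and \ref{threshold} give the following answers, with constants $1<K_0<K_1$ that do not depend on $d$:
\begin{itemize}
\item if $K\le K_0$, the estimate holds in the whole scaling range;
\item if $K\ge K_1$, it fails for $p<1+7d/3$, even for diagonal $A$;
\item if $A$ is a multiple of the identity, it holds in the whole scaling range as long as $K\le (d+3)/5$.
\end{itemize}
So the ratio at which the scaling range is lost is of order one for general diffusions, and at least of order $d$ for isotropic ones. We do not determine the critical exponent for every $K$; Remark \ref{open} lists what remains open.

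Both positive results come from showing that, away from its pole, the Green function is more integrable than it is at the pole. For general matrices we use a pathwise argument. A causal reproducing formula corrects the diffusion matrix so that the total covariance of the process becomes deterministic. The process is then Gaussian up to a Girsanov shift, whose energy is controlled by a Littlewood--Paley square function of $t\mapsto A_t$. For isotropic diffusions we refine the Gaussian regularization of \cite{HZ,LMMNSZ} so that no constant depends on the dimension. The counterexample steers the process onto a lattice in phase space at every scale.

Section \ref{sec2} contains the statements and a comparison with earlier work. Theorem \ref{main} is proved in Section \ref{sec3} and Theorem \ref{threshold} in Section \ref{sec4}.

\section{Aleksandrov estimates}\label{sec2}

For matrices, $\|\cdot\|$ is the operator norm, $|\cdot|$ the Hilbert--Schmidt norm, and $^*$ the transpose. We denote by $g_\Sigma$ the centered Gaussian density with covariance $\Sigma$. The Lorentz norm of a function on $\R\times\R^N$ is
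\[
 \|f\|_{p,1}=\int_0^\infty\big|\{|f|>s\}\big|^{1/p}ds .
\]
On a bounded set it is dominated by every $L^r$ norm with $r>p$.

\subsection{Homogeneous drifts and admissible processes}

Let $E=(I_d,0)^*\in\R^{N\times d}$ and define $d_j$ by $d_0+\dots+d_j=\operatorname{rank}(E,BE,\dots,B^jE)$. Assumption (H.2) means that this rank equals $N$ for large $j$; see \cite{LP}. Let $\ell$ be the number of non-zero $d_j$, and set
\[
 Q=\sum_{j=0}^{\ell-1}(2j+1)d_j,\qquad p_0=\frac Q2+1,\qquad \C(r)=\int_0^re^{uB}EE^*e^{uB^*}du .
\]
The matrix $\C(r)$ is positive definite for $r>0$. For \eqref{kin} we have $\ell=2$, $Q=4d$ and $p_0=2d+1$.

\begin{definition}
The matrix $B$ is \emph{homogeneous} if $B^\ell=0$ and there are matrices $D_r$, $r>0$, with $\det D_r=r^{Q/2}$ and $\sqrt r\,e^{ruB}E=D_re^{uB}E$ for all $u\in\R$.
\end{definition}

In that case $\det\C(r)=r^Q\det\C(1)$. The drift of \eqref{kin} is homogeneous, and so is that of any family of chains of integrators. By Brunovsk\'y's theorem \cite{Bru}, every controllable pair $(B,E)$ becomes such a family, with the same $d_j$, after a feedback and linear changes of the state and input variables. Thus:
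\begin{equation}\label{feedback}
 \text{there is $R\in\R^{d\times N}$ such that $B+ER$ is homogeneous, with the same $\ell$ and $Q$.}
\end{equation}

\begin{definition}
An \emph{admissible process} is a solution of
\begin{equation}\label{ito}
 dZ_t=(BZ_t+Eb_t)dt+EA_t^{1/2}dW_t,\qquad Z_0=z\in\R^N,
\end{equation}
where $W$ is a $d$-dimensional Brownian motion for a filtration $(\F_t)$, and $A_t$, $b_t$ are progressively measurable with $\lambda I_d\le A_t\le\Lambda I_d$ and $|b_t|\le H$. It is \emph{isotropic} if $A_t=\sigma_tI_d$ for a scalar process $\sigma$.
\end{definition}

\subsection{Main results}

\begin{theorem}\label{main}
For each $\ell$ there is $K_0(\ell)>1$, depending on nothing else, with the following property. Let {\rm(H.1)} and {\rm(H.2)} hold, and assume one of the conditions
\begin{itemize}
\item[{\rm\textbf{(C.1)}}] $K\le K_0(\ell)$;
\item[{\rm\textbf{(C.2)}}] the diffusion matrix takes values in the multiples of $I_d$, and
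\[
 K-1-\log K<\frac{9\,Q^2(Q-2)}{16\,\ell^2\log(4\ell^2)\,(Q+2)^2}.
\]
\end{itemize}
Let $T>0$ and let $\Omega\subset\R^N$ be bounded and open. Then the following hold with a constant $C$ depending only on $d,B,T,\Omega,\lambda,\Lambda,H$.
\begin{itemize}
\item[{\rm(i)}] For every admissible process starting in $\Omega$, with exit time $\tau_\Omega$, and every Borel function $f$,
\begin{equation}\label{krylov}
 \Ex\int_0^{T\wedge\tau_\Omega}|f(t,Z_t)|\,dt\le C\|f\|_{p_0,1}.
\end{equation}
If $B$ is homogeneous one may take $\Omega=\R^N$. The norm on the right may be replaced by $\|f\|_{L^p}$ for any $p>p_0$, with $C$ depending also on $p$.
\item[{\rm(ii)}] Let $\Omega_T={}]0,T[\times\Omega$ and $\partial_p\Omega_T=(\{T\}\times\overline\Omega)\cup([0,T]\times\partial\Omega)$. If $u\in C(\overline{\Omega_T})\cap C^2(\Omega_T)$ and $\LL u\ge-f$ almost everywhere, then
\begin{equation}\label{abp}
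 \sup_{\Omega_T}u\le\sup_{\partial_p\Omega_T}u^++C\|f^+\mathbf 1_{\Omega_T}\|_{p_0,1}.
\end{equation}
\end{itemize}
\end{theorem}

Estimate \eqref{krylov} says that the Green function lies in weak $L^{1+2/Q}$. The exponent cannot be lowered: for $A=I_d$ and homogeneous $B$ the transition density satisfies $\int g_{\C(t)}^{\,q}=c\,t^{-Q(q-1)/2}$, which is not integrable at $t=0$ when $q\ge1+2/Q$.

\begin{remark}\label{numbers}
For the operator \eqref{kin}, the inequality in (C.2) reads
\[
 K-1-\log K<\frac{9}{32\log2}\,\frac{d^2(2d-1)}{(2d+1)^2}.
\]
The right-hand side exceeds $(d-\frac32)/5$. So the condition holds when $d\ge2$ and $K\le(d+3)/5$. In dimension $d=3$ the right-hand side is larger than $0.37$, which allows $K=2$.
\end{remark}

To state the converse we use the Cauchy problem for \eqref{kin}. Suppose that $A$ satisfies (H.1), is measurable in $t$, and is Lipschitz in $(v,x)$ uniformly in $t$. Let $f\in C_c^\infty(]0,1[\times\R^{2d})$. By the main theorem of \cite{LPP}, the problem
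\begin{equation}\label{cauchy}
 \LL u=-f\ \text{ on }]0,1[\times\R^{2d},\qquad u(1,\cdot)=0
\end{equation}
has a unique bounded solution. The functions $u$, $\nabla_vu$, $\nabla_v^2u$ are bounded and continuous, and the equation holds in integrated form along the integral curves of $Y$.

Let $p_c(d,K)$ be the infimum of the $p>1$ for which $\|u\|_{L^\infty}\le C\|f\|_{L^p}$ holds for all such $A$ and $f$, with $C$ independent of the Lipschitz constant. By scaling, it depends on $\lambda,\Lambda$ only through $K$. Define $p_c^{\rm iso}(d,K)$ in the same way, allowing only multiples of the identity.

\begin{theorem}\label{threshold}
There are absolute constants $1<K_0<K_1$ such that, for every $d\ge1$:
\begin{itemize}
\item[{\rm(i)}] $p_c(d,K)=2d+1$ if $K\le K_0$;
\item[{\rm(ii)}] $p_c^{\rm iso}(d,K)=2d+1$ if $K\le(d+3)/5$;
\item[{\rm(iii)}] $p_c(d,K)\ge1+\frac73d$ if $K\ge K_1$, and diagonal matrices suffice to show it.
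\end{itemize}
\end{theorem}

\begin{remark}\label{open}
We have not found $p_c(d,K)$ for $K>K_0$, nor the best value of $K_0$. We do not know whether $K_0(\ell)$ can be taken independent of $\ell$. By (iii), some restriction on $K$ is needed for isotropic diffusions when $d=1$. We do not know whether one is needed when $d$ is large.
\end{remark}

\subsection{Comparison with the literature}

For uniformly parabolic operators the estimate holds with $p=d+1$ and any $K$ \cite{Kry}. In the kinetic case it was proved for some finite $p$ by Hao and Zhang \cite{HZ}. The note \cite{LMMNSZ} presents a similar proof, which its authors attribute to an AI system. The exponent obtained there is at least $c(d)K^2$, and neither paper establishes the scaling range.

That range was known when $A$ omits a variable. For $A=A(t,x)$ the operator is in divergence form, and the case $A=A(t,v)$ is a main result of \cite{LMM}; both allow any $K$. For $A=A(t,v,x)$, it is conjectured in \cite{LMM} that the critical exponent on a cylinder lies in $[2d+1,4d[$ and tends to $4d$ as $K\to\infty$. Theorem \ref{threshold} identifies the corresponding exponent on a strip in the regimes (i) and (ii). The stationary examples reported in \cite{LMM} rule out each $p<4d$ for a ratio that is allowed to depend on $p$ and $d$. The point of (iii) is that a single ratio destroys the scaling range in all dimensions at once.

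A ratio close to one can also be treated by perturbing the $L^p$ theory of \cite{BCM,DY}. The admissible size of $K-1$ is then the reciprocal of a Calder\'on--Zygmund constant, which depends on $p$ and $d$. Similarly, the Cordes--Landis condition under which Abedin and Tralli \cite{AT} proved Harnack's inequality is $K<1+\frac1{2d}$. Condition (C.1) does not deteriorate with $d$, and (C.2) improves with it.

The methods have the following origins. Section \ref{seciso} follows the scheme of \cite{HZ}: the interpolating Gaussian convolution, the average over its variance and the logarithmic telescoping all come from there. What we add is an entropy for the coefficient that is linear in $K$, an absorption step with no dimensional loss, and a localization in time that passes the exponent of the pole. In Section \ref{secgen}, comparing a martingale with one of deterministic bracket is in the spirit of \cite{EMZ,Leh}, and the role of the square function recalls \cite{FKP}. We have not seen the moment-matching formula \eqref{repro} used for this purpose. Section \ref{sec4} uses conditional expectations of the coefficients as in \cite{Gyo}.

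\section{Proof of Theorem \ref{main}}\label{sec3}

Everything rests on an estimate away from the pole, with an exponent strictly better than $p_0$.

\begin{proposition}\label{local}
Let $B$ be homogeneous and assume {\rm(C.1)} or {\rm(C.2)}. There are $p\in{}]1,p_0[$ and $C=C(d,B,\lambda,\Lambda)$ such that every process
\begin{equation}\label{model}
 Z_t=\int_0^te^{(t-s)B}EA_s^{1/2}dW_s
\end{equation}
satisfies $\int_1^2\Ex|f(t,Z_t)|\,dt\le C\|f\|_{L^p}$ for all Borel $f$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Suppose first that $B$ is homogeneous. If $Z$ has the form \eqref{model}, so does $t\mapsto D_\tau^{-1}Z_{\tau t}$. Hence, for every Borel set $\Gamma\subset\R\times\R^N$ and every $\tau>0$,
\[
 \int_\tau^{2\tau}\PP\big((t,Z_t)\in\Gamma\big)dt\le C\tau\big(\tau^{-p_0}|\Gamma|\big)^{1/p}.
\]
A starting point $z$ only translates $Z_t$ by $e^{tB}z$. A bounded drift $b$ is removed on $[0,T]$ by Girsanov's theorem, with a density that has all moments. By H\"older's inequality, the same bound therefore holds for every admissible process when $2\tau\le T$, with $p$ replaced by some $p_1\in{}]p,p_0[$. Summing over $\tau=2^{-k}T$, $k\ge1$, gives
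\begin{equation}\label{restricted}
 \int_0^T\PP\big((t,Z_t)\in\Gamma\big)dt\le C\sum_\tau\min\big\{\tau,\ \tau^{1-p_0/p_1}|\Gamma|^{1/p_1}\big\}\le C|\Gamma|^{1/p_0}.
\end{equation}
Take $\Gamma=\{|f|>s\}$ and integrate in $s$ to obtain \eqref{krylov} with $\Omega=\R^N$. The left-hand side of \eqref{restricted} is also at most $T$. Together with Chebyshev's inequality, this gives the $L^p$ version for $p>p_0$.

For general $B$, use \eqref{feedback}. Up to time $\tau_\Omega$, the process coincides with an admissible process for $B+ER$ whose drift is $(b_t-RZ_t)\mathbf 1_{\{t<\tau_\Omega\}}$. This drift is bounded, so the previous case applies.

(ii) Fix $(t,z)\in\Omega_T$, a time $T'\in{}]t,T[$ and an open set $\Omega'\Subset\Omega$ containing $z$. Extend and mollify the coefficients. This gives operators $\LL_n$ with smooth coefficients satisfying the same assumptions. On $[t,T']\times\overline{\Omega'}$ the functions $f_n=|(\LL_n-\LL)u|$ are uniformly bounded and tend to zero in measure, so their $L^{p_0,1}$ norms there tend to zero.

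Let $Z$ be the diffusion of $\LL_n$ started at $(t,z)$ and stopped on leaving $[t,T'[\times\Omega'$. By (i) it spends no time in null sets. It\^o's formula, the sign of $a$, and (i) give
\[
 u(t,z)\le\sup_{(\{T'\}\times\overline{\Omega'})\cup([t,T']\times\partial\Omega')}u^++C\|f^+\mathbf 1_{\Omega_T}\|_{p_0,1}+o(1).
\]
Let $n\to\infty$, and then $T'\uparrow T$ and $\Omega'\uparrow\Omega$.
\end{proof}

It remains to prove Proposition \ref{local}. From now on in this section $B$ is homogeneous, so $u\mapsto e^{uB}E$ is a polynomial of degree less than $\ell$. We write $p=1+1/\eps$, so that $p<p_0$ means $\eps>2/Q$.

\subsection{Preliminary results}

Choose $\varphi\in C_c^\infty(]1,2[)$, depending only on $\ell$, such that
\[
 \int\varphi(\rho)d\rho=0,\qquad\int\varphi(\rho)\rho^{-j-1}d\rho=1\quad(0\le j\le2\ell-2).
\]
This is possible because distinct powers are linearly independent. Put $\varphi_r(u)=r^{-1}\varphi(u/r)$, $c_1=\int|\varphi|\ge1$ and $c_2=\int\varphi^2$. The substitution $\rho=u/r$ gives, for $u>0$ and $0\le j\le2\ell-2$,
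\begin{equation}\label{repro}
 \int_0^\infty r^j\varphi_r(u)\,dr=u^j,\qquad\int_0^\infty|\varphi_r(u)|\,dr\le c_1,\qquad\int_0^\infty\varphi_r(u)^2dr=\frac{c_2}u .
\end{equation}
Only values $r\in{}]u/2,u[$ contribute to these integrals.

The next lemma is the classical exponential integrability of the square function of a bounded function. We include the proof to show that the dimension of the target does not enter.

\begin{lemma}\label{square}
Let $\delta$ be a measurable function on $\R$ with values in a Euclidean space, with $|\delta|\le M$, and set
\[
 S(T)^2=\int_0^2|(\varphi_r*\delta)(T)|^2\,\frac{dr}r .
\]
Then $\int_1^2\exp\big(S(T)^2/(c_3M^2)\big)dT\le2$, where $c_3$ depends only on $\varphi$.
\end{lemma}

\begin{proof}
For $k\ge0$ let $\mathcal D_k$ be the family of dyadic subintervals of $[1,2[$ of length $2^{-k}$. For $I\in\mathcal D_k$ put
\[
 s_I=\int_{|I|}^{2|I|}\sup_{T\in I}|(\varphi_r*\delta)(T)|^2\,\frac{dr}r ,
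\]
and let $s_k$ be the function equal to $s_I$ on each $I\in\mathcal D_k$. Then $S^2\le\sum_ks_k$. For $r\ge|I|$, the one-dimensional Sobolev inequality gives
\[
 |I|\sup_I|\varphi_r*\delta|^2\le2\int_I\big(|\varphi_r*\delta|^2+|(\varphi')_r*\delta|^2\big).
\]
Sum over the dyadic intervals $I$ contained in a given one, $I_0$. Only the values of $\delta$ on an interval of length $5|I_0|$ are involved. Since $\varphi$ and $\varphi'$ have mean zero, Plancherel's theorem yields
\[
 \sum_{I\subset I_0}|I|\,s_I\le L|I_0|,\qquad L=\tfrac12c_3M^2,
\]
for a suitable $c_3$. In other words, the conditional expectation of $\sum_{j\ge k}s_j$ given $\mathcal D_k$ is at most $L$. Now $(\sum_ks_k)^n\le n!\sum_{k_1\le\dots\le k_n}s_{k_1}\cdots s_{k_n}$, and successive conditioning gives $\int_1^2(\sum_ks_k)^n\le n!L^n$. Summing the exponential series finishes the proof.
\end{proof}

For the isotropic case set
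\[
 e(u)=e^{-uB}E,\qquad\Sigma(s,t)=\int_s^te(u)e(u)^*du .
\]
Since $B$ is nilpotent, $\det\Sigma(s,t)=\det\C(t-s)=(t-s)^Q\det\C(1)$.

\begin{lemma}\label{gram}
For $s\in\R$ and $r>0$,
\[
 e(s)e(s)^*\le\frac{\ell^2}r\,\Sigma(s,s+r),\qquad4\,\Sigma(s,s+r)\le\Sigma(s,s+4\ell^2r).
\]
\end{lemma}

\begin{proof}
Expansion in Legendre polynomials shows that $\sup_J|P|^2\le\ell^2|J|^{-1}\int_J|P|^2$ for every interval $J$ and every vector polynomial $P$ of degree less than $\ell$. Apply this to $P(u)=e(u)^*\xi$, first with $J=[s,s+r]$ and then with $J=[s,s+4\ell^2r]$.
\end{proof}

\subsection{Proof of Proposition \ref{local} under (C.1)}\label{secgen}

Multiplying $Z$ by a constant, we may assume $\lambda+\Lambda=2$. Put $\delta_t=A_t-I_d$ for $t\in[0,2]$, and $\delta_t=0$ otherwise. Then
\[
 \|\delta_t\|\le\kappa:=\frac{K-1}{K+1},\qquad|\delta_t|^2\le\kappa^2d .
\]
We take $\eps=3/Q\le3$, and define $K_0(\ell)$ by the requirements
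\begin{equation}\label{kappa}
 \kappa c_1^2\le\tfrac1{20},\qquad168\,c_2c_3\kappa^2\le1 .
\end{equation}
Let $S(T)$ be the random square function of $t\mapsto\delta_t$. Since $d\le Q$, we have $56\eps c_2\le(c_3\kappa^2d)^{-1}$. Lemma \ref{square}, applied to each path, gives
\begin{equation}\label{HT}
 \int_1^2\mathcal H(T)\,dT\le2,\qquad\mathcal H(T):=\Ex\exp\big(56\,\eps c_2S(T)^2\big).
\end{equation}
In Steps 1--3 we fix $T\in[1,2]$ with $\mathcal H(T)<\infty$.

\medskip\noindent\emph{Step 1: a diffusion matrix with deterministic total covariance.}
For $0\le t<T$ define
\[
 \widetilde A_t=A_t-(\varphi_{T-t}*\delta)(T).
\]
The convolution involves $\delta_s$ only for $T-s>T-t$, so $\widetilde A$ is progressively measurable. By \eqref{kappa}, both $A_t$ and $\widetilde A_t$ lie between $\frac12I_d$ and $\frac32I_d$. By \eqref{repro} and Fubini's theorem, for $0\le j\le2\ell-2$,
\[
 \int_0^Tr^j(\varphi_r*\delta)(T)\,dr=\int_0^T(T-s)^j\delta_s\,ds,\qquad\text{that is,}\qquad\int_0^T(T-t)^j(\widetilde A_t-I_d)\,dt=0 .
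\]
As $e^{uB}E$ has degree less than $\ell$, it follows that, on every path,
\begin{equation}\label{detcov}
 \int_0^Te^{(T-t)B}E\widetilde A_tE^*e^{(T-t)B^*}dt=\C(T).
\end{equation}

Let $h_t=A_t^{1/2}-\widetilde A_t^{1/2}$. It solves $A_t^{1/2}h_t+h_t\widetilde A_t^{1/2}=A_t-\widetilde A_t$, so
\[
 h_t=\int_0^\infty e^{-uA_t^{1/2}}(A_t-\widetilde A_t)e^{-u\widetilde A_t^{1/2}}du .
\]
Both norms of $h_t$ are therefore bounded by those of $A_t-\widetilde A_t$, and
\begin{equation}\label{hbound}
 \|h_t\|\le\kappa c_1,\qquad\int_0^T\frac{|h_t|^2}{T-t}\,dt\le S(T)^2 .
\end{equation}

\medskip\noindent\emph{Step 2: the remaining noise is a drift.}
For $0<r<T$ and $0\le s\le T$ put
\[
 \xi_s(r)=\int_0^s\varphi_r(T-u)h_u\,dW_u,\qquad w(r)=\xi_T(r).
\]
We have $w(r)=\xi_{T-r}(r)$, so $t\mapsto w(T-t)$ is adapted. An integration by parts shows that it has a continuous version on $[0,T[$. The stochastic Fubini theorem applies, because $r^j\|\varphi_r\|_{L^2}=\sqrt{c_2}\,r^{j-1/2}$ is integrable on $]0,T[$. With \eqref{repro} it gives
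\[
 \int_0^Tr^jw(r)\,dr=\int_0^T(T-u)^jh_u\,dW_u\qquad(0\le j<\ell).
\]
Consequently
\begin{equation}\label{shift}
 Z_T=\int_0^Te^{(T-t)B}E\widetilde A_t^{1/2}\big(dW_t+\theta_t\,dt\big),\qquad\theta_t=\widetilde A_t^{-1/2}w(T-t).
\end{equation}
Moreover $\int_0^T|\theta_t|^2dt\le2\mathcal E$, where $\mathcal E=\int_0^T|w(r)|^2dr$. We claim that
\begin{equation}\label{energy}
 \Ex\exp\big(\gamma\mathcal E-2\gamma c_2S(T)^2\big)\le1\qquad\text{for }0<\gamma\le100 .
\end{equation}
To see this, define deterministic weights by
\[
 \frac1{\gamma_s(r)}=\frac1{2\gamma}+2\kappa^2c_1^3\int_0^s|\varphi_r(T-u)|\,du .
\]
Since $4\gamma\kappa^2c_1^4\le1$, we have $\gamma\le\gamma_s(r)\le2\gamma$. Let $\Phi_s=\int_0^T\gamma_s(r)|\xi_s(r)|^2dr$. For $s<T$, It\^o's formula gives
\[
 d\Phi_s=\Big(\int\partial_s\gamma_s|\xi_s|^2dr+|h_s|^2\int\gamma_s\varphi_r(T-s)^2dr\Big)ds+2\Big\langle\int\gamma_s\varphi_r(T-s)\xi_s\,dr,\ h_s\,dW_s\Big\rangle .
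\]
By Cauchy--Schwarz, \eqref{repro} and \eqref{hbound},
\[
 \frac12\,\frac{d\langle\Phi\rangle_s}{ds}\le2\kappa^2c_1^3\int\gamma_s^2\,|\varphi_r(T-s)|\,|\xi_s|^2dr=-\int\partial_s\gamma_s|\xi_s|^2dr .
\]
The second drift term of $\Phi$ is at most $2\gamma c_2|h_s|^2/(T-s)$. Hence
\[
 \exp\Big(\Phi_s-2\gamma c_2\int_0^s\frac{|h_u|^2}{T-u}\,du\Big)
\]
is a positive local supermartingale on $[0,T[$ starting from $1$. Since $\Phi_s\ge\gamma\int_{T-s}^T|w(r)|^2dr$, Fatou's lemma and \eqref{hbound} prove \eqref{energy}.

Taking $\gamma=28\eps\le84$ and using Cauchy--Schwarz, we get
\begin{equation}\label{expE}
 \Ex\,e^{14\eps\mathcal E}\le\mathcal H(T)^{1/2}.
\end{equation}
In particular, $\mathcal E$ is finite almost surely.

\medskip\noindent\emph{Step 3: change of measure.}
Let
\[
 \mathcal Z_t=\exp\Big(-\int_0^t\theta\cdot dW-\frac12\int_0^t|\theta|^2\Big),\qquad\tau_n=T\wedge\inf\Big\{t:\int_0^t|\theta|^2\ge n\Big\}.
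\]
Under $\PP_n=\mathcal Z_{\tau_n}\PP$, the process $W^n=W+\int_0^{\cdot\wedge\tau_n}\theta\,dt$ is a Brownian motion. The vector $\int_0^Te^{(T-t)B}E\widetilde A_t^{1/2}dW^n_t$ is the terminal value of a continuous $\PP_n$-martingale whose terminal bracket is deterministic, by \eqref{detcov}. The complex exponential martingale then shows that its law is $g_{\C(T)}$. By \eqref{shift} it equals $Z_T$ on $\{\tau_n=T\}$. Letting $n\to\infty$, we obtain
\[
 \Ex\big[|f(T,Z_T)|^p\mathcal Z_T\big]\le\int|f(T,z)|^pg_{\C(T)}(z)\,dz\le C\|f(T,\cdot)\|_{L^p}^p .
\]
Next, Cauchy--Schwarz and the supermartingale property of stochastic exponentials give
\[
 \Ex\,\mathcal Z_T^{-\eps}\le\Big(\Ex\exp\Big((2\eps^2+\eps)\int_0^T|\theta|^2\Big)\Big)^{1/2}\le\big(\Ex\,e^{14\eps\mathcal E}\big)^{1/2}\le\mathcal H(T),
\]
where we used $\eps\le3$, \eqref{expE} and $\mathcal H\ge1$. Since $1/(p-1)=\eps$, H\"older's inequality yields
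\[
 \Ex|f(T,Z_T)|\le C\|f(T,\cdot)\|_{L^p}\,\mathcal H(T)^{1-1/p}.
\]
Integrate over $T\in[1,2]$, apply H\"older's inequality once more, and use \eqref{HT}.\qed

\subsection{Proof of Proposition \ref{local} under (C.2)}\label{seciso}

Here $A_t=\sigma_tI_d$. Put $q=1+\eps$ and
\[
 \vartheta=\frac89\,\ell^2\log(4\ell^2)\,(K-1-\log K)\,\frac{\eps q^2}{1-\eps}.
\]
Condition (C.2) forces $Q>2$ and says that $\vartheta<1$ for $\eps=2/Q$. Fix $\eps\in{}]2/Q,1[$ for which $\vartheta<1$ still holds.

Let $\mu_s$ be the law of $e^{-sB}Z_s=\int_0^se(u)\sqrt{\sigma_u}\,dW_u$. Since $\det e^{sB}=1$, it suffices to bound $\int_1^2\|\mu_t\|_{L^q}^qdt$.

We may assume that $\mu_t$ has a density bounded uniformly in $t\in[\frac12,2]$, provided our final constant does not depend on this bound. Indeed, replace $\sigma_t$ by $\sigma_{t-1/n}$, with $\sigma=\lambda$ at negative times. Conditionally on $\F_{t-1/n}$, the new process at time $t$ is Gaussian with covariance at least $\lambda\Sigma(t-1/n,t)$. As $n\to\infty$ it converges to the original one in $L^2$, and the estimate passes to the limit.

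Define the measure $m_s(dy)=\Ex[\sigma_s;\,e^{-sB}Z_s\in dy]$. For a positive definite $\Sigma$ set
\[
 \rho=\mu_s*g_\Sigma,\qquad\beta=\frac{m_s*g_\Sigma}\rho\in[\lambda,\Lambda],\qquad F_s(\Sigma)=\int\rho^q,\qquad G_s(\Sigma)=\int\rho^q\psi(\beta),
\]
where $\psi(\beta)=\beta\log(\beta/\Lambda)-\beta+\Lambda$. On $[\lambda,\Lambda]$ we have
\begin{equation}\label{psi}
 0\le\psi\le\lambda(K-1-\log K),\qquad\psi''=1/\beta,\qquad\beta\,\psi'^2\le2\psi .
\end{equation}
With $\beta=\Lambda e^{-x}$, the last inequality is $1+x+x^2/2\le e^x$.

The function $\rho$ is smooth, positive and bounded. Its derivatives, as well as $|\nabla\rho|^2/\rho$ and $\rho|\nabla\beta|^2$, are integrable, locally uniformly in $\Sigma$. This justifies the differentiations and integrations by parts below.

\medskip\noindent\emph{Step 1: dissipation of $G$.}
Let $\Theta\ge0$ and write $\langle\xi,\eta\rangle_\Theta=\langle\Theta\xi,\eta\rangle$. Along $\Sigma+u\Theta$, both $\rho$ and $\beta\rho$ solve the heat equation $\partial_u=\frac12\operatorname{tr}(\Theta\nabla^2)$. Therefore
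\[
 -\partial_uG_s=\frac12\int\rho^q\Big(\psi''|\nabla\beta|_\Theta^2+2\eps\psi'\langle\nabla\beta,\nabla\log\rho\rangle_\Theta+q\eps\psi\,|\nabla\log\rho|_\Theta^2\Big).
\]
Minimize the bracket over $\nabla\log\rho$ and use \eqref{psi}. Since $1-2\eps/q=(1-\eps)/q$, we find
\begin{equation}\label{diss}
 -\partial_uG_s\ge\frac{1-\eps}{2q}\int\rho^q\,\frac{|\nabla\beta|_\Theta^2}\beta .
\end{equation}
In particular, $G_s$ is non-increasing in $\Sigma$.

\medskip\noindent\emph{Step 2: evolution of $F$.}
Fix $t$ and $\nu\in[\lambda/4,\lambda[$, take $\Sigma=\nu\Sigma(s,t)$ with $s<t$, and write $\nabla_e=e(s)^*\nabla$. By It\^o's formula, $\partial_s\rho=\frac12\nabla_e\cdot\nabla_e\big((\beta-\nu)\rho\big)$. Hence, for almost every $s$,
\[
 \frac d{ds}F_s\big(\nu\Sigma(s,t)\big)=-\frac{q\eps}2\int\rho^q\Big((\beta-\nu)|\nabla_e\log\rho|^2+\nabla_e\beta\cdot\nabla_e\log\rho\Big)\le\frac{q\eps}8\int\rho^q\,\frac{|\nabla_e\beta|^2}{\beta-\nu}.
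\]
We have $\beta-\nu\ge\beta(1-\nu/\lambda)$. Lemma \ref{gram} and \eqref{diss}, with $\Theta=\Sigma(s,t)$, then give
\begin{equation}\label{evol}
 \Big(1-\frac\nu\lambda\Big)\frac d{ds}F_s\big(\nu\Sigma(s,t)\big)\le-\frac{\eps q^2\ell^2}{4(1-\eps)(t-s)}\,\partial_\nu G_s\big(\nu\Sigma(s,t)\big).
\end{equation}
Introduce the average
\[
 \mathbf F(s,t)=\frac{32}{9\lambda}\int_{\lambda/4}^\lambda\Big(1-\frac\nu\lambda\Big)F_s\big(\nu\Sigma(s,t)\big)\,d\nu ,
\]
whose weight has total mass one, and the non-increasing function $\mathbf G_s(r)=G_s\big(\frac\lambda4\Sigma(s,s+r)\big)$. By Lemma \ref{gram}, $G_s(\lambda\Sigma(s,s+r))\ge\mathbf G_s(4\ell^2r)$. Integrating \eqref{evol} in $\nu$, we obtain
\begin{equation}\label{evol2}
 \partial_s\mathbf F(s,t)\le\frac{8\eps q^2\ell^2}{9\lambda(1-\eps)}\,\frac{\mathbf G_s(t-s)-\mathbf G_s(4\ell^2(t-s))}{t-s}.
\end{equation}

\medskip\noindent\emph{Step 3: absorption.}
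Let $\frac12\le t_2<t_1\le1$ and $t\in[t_1,2]$. Lower semicontinuity of the norm gives $\|\mu_t\|_{L^q}^q\le\liminf_{s\uparrow t}\mathbf F(s,t)$. The supremum bound on the Gaussian kernel gives $\mathbf F(t_2,t)\le C(t_1-t_2)^{-Q\eps/2}$.

Integrate \eqref{evol2} over $s\in{}]t_2,t[$ and then over $t\in[t_1,2]$. Its right-hand side is non-negative, and by \eqref{psi} and Young's convolution inequality,
\[
 \int_0^\infty\frac{\mathbf G_s(r)-\mathbf G_s(4\ell^2r)}r\,dr\le\log(4\ell^2)\sup_r\mathbf G_s(r)\le\log(4\ell^2)\,\lambda(K-1-\log K)\,\|\mu_s\|_{L^q}^q .
\]
Thus $\mathcal I(t)=\int_t^2\|\mu_s\|_{L^q}^qds$ satisfies
\[
 \mathcal I(t_1)\le\vartheta\,\mathcal I(t_2)+C(t_1-t_2)^{-Q\eps/2}.
\]
Choose $\omega\in{}]0,1[$ with $\vartheta\omega^{-Q\eps/2}<1$ and iterate along the points $(1+\omega^j)/2$, $j\ge0$. Since $\mathcal I(\frac12)<\infty$, the remainder tends to zero. We conclude that $\mathcal I(1)\le C(d,B,\lambda,\Lambda)$.\qed

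\section{Proof of Theorem \ref{threshold}}\label{sec4}

In this section $B$ is the drift of \eqref{kin} and $z=(v,x)$. Let $u$ solve \eqref{cauchy}. It\^o's formula holds for $u$ along any process $dZ=BZ\,dt+EA_t^{1/2}dW$ with bounded $A_t$:
\begin{equation}\label{itou}
 \Ex\,u(t,Z_t)=-\Ex\int_t^1\Big(Yu+\frac12\operatorname{tr}(A_s\nabla_v^2u)\Big)(s,Z_s)\,ds .
\end{equation}
To see this, mollify $(s,y)\mapsto u(s,e^{sB}y)$ in $y$. The mollification commutes with $\partial_s$ and with $e(s)^*\nabla$, and one passes to the limit by bounded convergence.

The counterexample is built from the following one-dimensional process. We write $\ent$ for differential entropy.

\begin{proposition}\label{lattice}
There are absolute constants $\varsigma\in{}]0,1[$ and $C$ with the following property. For each $n\ge1$ there are a set $\mathcal T_n\subset[0,1]$ of measure $5^{-n}$, a number $\eta_n>0$, and a process $Z=(V,X)$ in $\R^2$ with
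\[
 dV_t=\sqrt{\sigma_t}\,dW_t,\qquad dX_t=V_t\,dt,\qquad Z_0=0,\qquad\varsigma\le\sigma_t\le\varsigma^{-2},
\]
such that
\[
 \frac1{|\mathcal T_n|}\int_{\mathcal T_n}\ent\big(Z_T+e^{TB}\xi\big)\,dT\le C-n\log45
\]
for every random vector $\xi$ independent of $Z$, with a bounded density and $\Ex|\xi|^2\le\eta_n$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{threshold}]
The case of constant coefficients shows that $p_c\ge p_c^{\rm iso}\ge2d+1$. For $A$ Lipschitz in $z$, apply \eqref{itou} to the diffusion of $\LL$ started at $(t,z)$. This gives $u(t,z)=\Ex\int_t^1f(s,Z_s)\,ds$. Parts (i) and (ii) now follow from Theorem \ref{main}(i) and Remark \ref{numbers}, with $K_0=K_0(2)$.

For (iii), let $K_1=\varsigma^{-3}$. Let $Z$ consist of $d$ independent copies of the process of Proposition \ref{lattice}, so that $A_t$ is diagonal with entries in $[\varsigma,\varsigma^{-2}]$. Add independent initial values $\xi^i\in\R^2$ with density proportional to $\exp(-\sqrt{1+|\xi/\eta|^2})$, where $\eta$ is so small that $\Ex|\xi^i|^2\le\eta_n$. Let $\rho_t$ be the density of $\bar Z_t=Z_t+e^{tB}\xi$, and put
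\[
 A(t,z)=\Ex\big[A_t\mid\bar Z_t=z\big].
\]
The density of $e^{tB}\xi$ is positive and has bounded logarithmic gradient, uniformly in $t\in[0,1]$. So $A(t,z)$ is diagonal, has entries in $[\varsigma,\varsigma^{-2}]$, is measurable in $t$, and is Lipschitz in $z$ uniformly in $t$.

Solve \eqref{cauchy} with this coefficient and apply \eqref{itou} to $\bar Z$. Conditioning on $\bar Z_s$ gives
\[
 \int_0^1\!\!\int f\rho=\Ex\,u(0,\xi)\le\|u\|_{L^\infty}.
\]
If the estimate held with exponent $p=1+1/\eps$, then $\int_0^1\!\int\rho^{1+\eps}$ would be bounded independently of $n$. However, Jensen's inequality, applied first in $z$ and then in $T$, gives
\[
 \int_0^1\!\!\int\rho^{1+\eps}\ge\int_{\mathcal T_n}e^{-\eps\ent(\bar Z_T)}dT\ge5^{-n}\exp\big(\eps d\,(n\log45-C)\big).
\]
This is unbounded when $p-1<d\log45/\log5$. Finally, $\log45/\log5>7/3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lattice}]
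We fix a large integer $m$ and a small $\varsigma$, both chosen in Step 3. Constants $C$ in Steps 1 and 2 do not depend on $m$, $\varsigma$ or $n$.

\medskip\noindent\emph{Step 1: cycles.}
We define recursively an \emph{$n$-cycle}, which is a rule for choosing $\sigma$ on a time interval, whatever the state at its left endpoint. We describe it on $[0,1]$. On an interval of length $\tau$ it is defined by the scaling $(t,v,x)\mapsto(\tau t,\tau^{1/2}v,\tau^{3/2}x)$ and a shift in time.

In a $0$-cycle, $\sigma=1$. In an $n$-cycle with $n\ge1$, the \emph{window} $[\frac45,1]$ is cut into $m$ equal intervals, each carrying an $(n-1)$-cycle. On $[0,\frac45]$ we set $\sigma=\varsigma$, except during two fast phases in which $\sigma=\varsigma^{-2}$:
\begin{itemize}
\item The first starts at time $0$. It ends when the martingale $X_t+(\frac45-t)V_t$ hits $\Z$, and at time $\varsigma$ at the latest.
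\item The second starts at time $\frac45-\varsigma$. It ends when $V_t$ hits $\frac54\Z$, and at time $\frac45$ at the latest.
\end{itemize}

A martingale confined to an interval of length $\Delta$ has variance at most $\Delta^2/4$. Conditionally on the past at time $0$, we therefore have
\[
 \Ex\int_0^{4/5}\sigma_t\,dt\le\frac1{4(\frac45-\varsigma)^2}+\frac{25}{64}+\varsigma .
\]
As $\varsigma\to0$ this tends to $\frac{25}{32}<\frac45$. So for small $\varsigma$, induction on $n$ gives
\begin{equation}\label{budget}
 \Ex\int_J\sigma_t\,dt\le|J|\qquad\text{for every interval $J$ carrying a cycle.}
\end{equation}

Each fast phase has expected duration at most $C\varsigma^2$. It thus reaches its time limit with probability at most $C\varsigma$. Between the end of its phase and time $\frac45$, each of the two martingales gains variance at most $2\varsigma$. The first martingale equals $X_{4/5}$ at time $\frac45$. Hence, uniformly in the initial state,
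\begin{equation}\label{near}
 \Ex\,\operatorname{dist}\big(Z_{4/5},\ \tfrac54\Z\times\Z\big)^2\le C\varsigma .
\end{equation}

Run an $n$-cycle on $[0,1]$ from $Z_0=0$, and let $\mathcal T_n$ be the union of the intervals carrying its $0$-cycles. Then $|\mathcal T_n|=5^{-n}$.

\medskip\noindent\emph{Step 2: entropy between consecutive scales.}
Almost every $T\in\mathcal T_n$ lies in a unique chain $[0,1]=J_0\supset\dots\supset J_n$ of intervals carrying cycles, with $|J_k|=\tau_k:=(5m)^{-k}$. Let $i_k\in\{1,\dots,m\}$ be the position of $J_k$ in the window of $J_{k-1}$. If $T$ is uniform on $\mathcal T_n$, each $i_k$ is uniform.

Fix $T$. For $0\le k<n$, let $t_k$ be the left endpoint of the window of $J_k$. Let $L_k$ be a point nearest to $Z_{t_k}$ in the lattice $\frac54\tau_k^{1/2}\Z\times\tau_k^{3/2}\Z$, whose cells have area $\frac54\tau_k^2$. Let $U_k$ be $L_k$ plus an independent vector uniformly distributed on the centered cell.

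Take $1\le k<n$, rescale so that $\tau_{k-1}=1$, and put $s=i_k/(5m)$. The difference $U_k-e^{(t_k-t_{k-1})B}L_{k-1}$ is the sum of three terms.
\begin{itemize}
\item The martingale increment $\int_{t_{k-1}}^{t_k}(1,t_k-u)\sqrt{\sigma_u}\,dW_u$. The vector $(1,t_k-u)$ varies by $O(1/m)$ on each subinterval of the window. By \eqref{budget}, the covariance is at most $\C(s)+Cm^{-1}I_2$.
\item The transported error $e^{(t_k-t_{k-1})B}(Z_{t_{k-1}}-L_{k-1})$. It is orthogonal to the first term and has second moment at most $C\varsigma$, by \eqref{near}.
\item The rounding error $U_k-Z_{t_k}$, which is bounded by $Cm^{-1/2}$.
\end{itemize}
The matrix of second moments of the sum is therefore at most $\C(s)+\omega I_2$, where $\omega=C(\varsigma+m^{-1/2})$.

Write $\mathbf H$ for Shannon entropy, so that $\mathbf H(L_k\mid L_{k-1})=\ent(U_k\mid L_{k-1})-\log(\frac54\tau_k^2)$. Gaussian laws maximize entropy for given second moments. Undoing the scaling, we get
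\begin{equation}\label{step}
 \mathbf H(L_k\mid L_{k-1})\le\log\frac{\tau_{k-1}^2}{\tau_k^2}+\log\frac{8\pi e}5+\frac12\log\det\Big(\C\Big(\frac{i_k}{5m}\Big)+\omega I_2\Big).
\end{equation}
In the same way $\mathbf H(L_0)\le C$. Also, if $\eta_n$ is small enough,
\[
 \ent\big(Z_T+e^{TB}\xi\mid L_{n-1}\big)\le C+\log\tau_{n-1}^2 .
\]

\medskip\noindent\emph{Step 3: choice of the parameters.}
Since $\det\C(s)=s^4/12$, we have
\[
 \log\frac{8\pi e}5+5\int_0^{1/5}\frac12\log\det\C(s)\,ds=-\log\frac{125\,e\sqrt{12}}{8\pi}<-\log46 .
\]
By monotone convergence, the left-hand side stays below $-\log46$ when $\C(s)$ is replaced by $\C(s)+\omega_0I_2$ for a small $\omega_0>0$. Now choose $m$ large and $\varsigma$ small so that $\omega\le\omega_0$ and the corresponding Riemann sum is below $-\log45$. Then the last two terms of \eqref{step}, averaged over $i_k$, add up to at most $-\log45$.

By the chain rule,
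\[
 \ent\big(Z_T+e^{TB}\xi\big)\le\mathbf H(L_0)+\sum_{k=1}^{n-1}\mathbf H(L_k\mid L_{k-1})+\ent\big(Z_T+e^{TB}\xi\mid L_{n-1}\big).
\]
The terms involving the $\tau_k$ cancel. Averaging over $T\in\mathcal T_n$ gives the bound $C-(n-1)\log45$, which proves the claim.
\end{proof}

\end{document}
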